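\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{framed,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Cutwidth in Time $2^{O(k\log k)}\,n^{O(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exact computation of cutwidth, which asks for a vertex ordering that minimizes the largest number of edges leaving a prefix. Whether an $n$-vertex graph has cutwidth at most $k$ can be decided in time $2^{O(k^2)}n$ by dynamic programming over typical sequences. The quadratic exponent has stood for two decades. We give a deterministic algorithm that runs in time $2^{O(k\log k)}n^{O(1)}$.

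Our starting point is the theory of dominant schedules from peak memory scheduling. It shows that one may always commit to a sequence of steps that climbs over a peak and ends in a lower valley. We build a library of $2^{O(k\log k)}n^{O(1)}$ such sequences, rich enough that a greedy algorithm using only the library finds an ordering of width at most $k$ whenever one exists. Each entry is grown outward from its highest point using earlier entries. The main technical step shows that the cut edges relevant to an entry can be guessed with $O(\log k)$ bits each.
\end{abstract}

\tableofcontents

\section{Introduction}

Cutwidth is one of the oldest graph layout problems. We place the vertices of a graph on a line and try to keep the number of edges over every gap small. The problem arose in circuit layout, and it also describes the memory needed to process a graph one vertex at a time. It is NP-hard, even on planar graphs of maximum degree three \cite{MS88}. It is therefore natural to ask how the running time must depend on the width $k$.

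Thilikos, Serna and Bodlaender \cite{TSB05} gave a linear-time algorithm for each fixed $k$. Its dependence on $k$ is $2^{O(k^2)}$; see the discussion by Giannopoulou et al.\ \cite{GPRTW19}, who gave a simpler algorithm with running time $2^{O(k^2\log k)}n$. The method of \cite{TSB05} is that of typical sequences \cite{BK96}. A partial solution is summarized by $\Theta(k)$ sequences of $\Theta(k)$ bits each, which accounts for the square. Bodlaender, Jaffke and Telle \cite{BJT} describe getting below this bound as a long-standing problem, stating it for the sister parameter pathwidth. To our knowledge, no algorithm for cutwidth with running time $2^{o(k^2)}n^{O(1)}$ has been published. We make the exponent nearly linear.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex multigraph $G$ and an integer $k\ge2$, runs in time $2^{O(k\log k)}n^{O(1)}$ and either finds an ordering of width at most $k$ or correctly reports that none exists.
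\end{theorem}

Parallel edges are allowed, so the theorem covers positive integer edge weights. The dependence on $n$ is polynomial, not linear. We make no claim about pathwidth: our search repeatedly chooses among the $O(k)$ edges that leave a region, and a small vertex separator offers no such short list.

\subsection{Comparison of Models}

Jin, Purohit, Svitkina, Vee and Wang \cite{JPSVW} study topological orderings of a DAG, where the cost of a prefix is the sum of its node weights. They prove that a single \emph{dominant} schedule is best at all peaks and all valleys at once. They construct it by passing a peak, moving on to a minimum cut, and committing to everything done so far. Their \emph{linearization} technique then stores the schedule of a subgraph and reuses it.

In our model there are no precedence constraints, and the cost of a prefix is the size of a cut. The exchange argument behind commitment needs only submodularity, so it carries over (Lemma~\ref{lem:pull}). Linearization does not carry over directly, because it needs an isolated subgraph and a general graph may have none. We instead store a schedule for a region together with the state of the region's boundary edges.

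\subsection{Technical Overview and Our Contributions}

\paragraph{Hills and rules.}
A \emph{hill} is a sequence of steps that starts at a vertex set, climbs, and ends at the first lower valley. Its \emph{allowance} is the amount by which it climbs. Taking a hill that fits under the bound $k$ is always safe, so the whole difficulty lies in finding one. A hill is local, and we store it as a \emph{rule} that applies to every set with the same boundary pattern. There may be far too many rules to list them all. We show that a small library suffices.

\medskip\noindent\textbf{Theorem~\ref{thm:library}} (informal)\textbf{.} \emph{In time $2^{O(k\log k)}n^{O(1)}$ one can build a library such that, whenever a vertex set has a hill that fits under $k$, some library rule applies to that set and fits under $k$.}

\paragraph{Growing a hill from its peak.}
We build the library in order of increasing allowance. To find a new hill, we fix the vertex $t$ that is moved at its highest point and walk down both slopes using rules already in the library. We do not know the cut at the peak, and there are $n^{\Theta(k)}$ candidates. So we explore the graph outward from $t$ and guess cut edges only when they are needed. When the walk is stuck, library rules serve as probes. Either the probes cover the missing step, or that step leaves them through one of $O(k)$ edges and a submodular rank increases. In total there are $O(k)$ such guesses.

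\paragraph{Revealing a region.}
We must also guess the cut inside each probe, and a probe can be large. Here we use the fact that a probe is cheap to sweep. A cut edge lying in the middle of an easy stretch could be moved away, and this would give a better peak. Hence cut edges lie only near a few hard places. Lemma~\ref{lem:reveal} turns this into a cost of $O(\log k)$ bits per new cut edge. The peak has at most $k$ cut edges, which gives the bound.

\subsection{Related work}

Gurari and Sudborough \cite{GS84} gave an $O(n^k)$-time algorithm for cutwidth, and Yannakakis \cite{Yan85} solved trees in polynomial time. Recent work treats approximation \cite{Anand} and structural parameters \cite{JJPS}. Korhonen and Oum \cite{KO26} obtained the dependence $2^{O(k^2)}$ for branch-width of connectivity functions. This covers carving-width, the tree-shaped analogue of cutwidth.

Several of our ingredients have precedents. Dominance appears in the work of Liu \cite{Liu87} on trees, in the typical sequences of \cite{BK96,BJT}, and in a theorem of Brightwell and Winkler \cite{BW09} on submodular functions. Commitment to a lower valley drives the $n^{O(k)}$-time algorithms of Tamaki \cite{Tam11} and Nagamochi \cite{Nag12}. Lemmas~\ref{lem:pull}--\ref{lem:transfer} are forms of these known uncrossing arguments. Deriving new rules from a peak with two descents is in the spirit of Knuth--Bendix completion \cite{KB70}. Charging a guess to an increase in flow goes back to important separators \cite{Marx06}. Our contribution is the small library, the exploration that builds it, and the revealing procedure.

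\section{Model and Preliminaries}\label{sec:prelim}

Let $G=(V,E(G))$ be a loopless multigraph on $n$ vertices. For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one end in $S$, and let $f(S)=|\delta(S)|$. The function $f$ is symmetric and submodular. The \emph{width} of an ordering of $V$ is the maximum of $f$ over its prefixes, and the \emph{cutwidth} is the least width of an ordering. We may assume that $G$ is connected. We may also assume that all degrees are at most $2k$, since otherwise the cutwidth exceeds $k$.

We write $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$, and $N[S]=S\cup N(S)$. We write $[S,T]=\{Z:S\subseteq Z\subseteq T\}$. The \emph{color} of a vertex with respect to $S$ is \emph{in} if it belongs to $S$ and \emph{out} otherwise. To \emph{flip} a vertex is to change its color.

We break ties in two ways. First, set
\[ g(S)=f(S)-\frac{|S|}{n+1}, \]
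and write $S\prec T$ if $g(S)<g(T)$ and $S\preceq T$ if $g(S)\le g(T)$. The function $g$ is submodular, and $S\preceq T$ implies $f(S)\le f(T)$. Distinct nested sets have distinct values of $g$. Therefore $g$ has a unique minimizer on each interval, and this set also minimizes $f$ there. It can be found by a minimum cut computation. Second, fix distinct \emph{priorities} $\eta(v)\in\{1,\dots,n\}/(n+1)$ for the vertices.

\begin{definition}[Chains and descents]
A \emph{move} passes between $Z$ and $Z+v$, in either direction. Its \emph{height} is $\max\{f(Z),f(Z+v)\}+\eta(v)$. A \emph{chain} is a sequence of consecutive moves that all add vertices (an \emph{upward} chain) or all remove vertices (a \emph{downward} chain). Its height is the largest height of its moves. A \emph{descent} from $S$ is a chain from $S$ to a set $T\prec S$.
\end{definition}

Thus the cutwidth is at most $k$ if and only if some chain from $\emptyset$ to $V$ has height less than $k+1$. The proofs of the three lemmas in this section are in Appendix~\ref{app:prelim}.

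\begin{lemma}[Pulling]\label{lem:pull}
Suppose $T$ minimizes $g$ on $[S,T]$. Then every $Z\supseteq S$ satisfies $f(Z\cup T)\le f(Z)$, and $Z\cup T\prec Z$ unless $T\subseteq Z$. So taking the union with $T$ of a chain of supersets of $S$ deletes the moves of vertices of $T$ and raises no other move.

Dually, if $T$ minimizes $g$ on $[T,S]$, the same holds for subsets $Z$ of $S$ and their intersections with $T$.
\end{lemma}

\subsection{Hills and Rules}

\begin{definition}[Hill]
A \emph{hill} at $S$ is a nonempty chain from $S$ that flips a set $R$, ending with a vertex $c$, such that
\begin{enumerate}[label=(H\arabic*),nosep]
\item $S$ minimizes $g$ among the sets $S\sd Y$ with $Y\subseteq R-c$, and
\item $S\sd R$ minimizes $g$ among the sets $S\sd Y$ with $Y\subseteq R$.
\end{enumerate}
We call $R$ its \emph{region}. Its \emph{allowance} is its height minus $f(S)$.
\end{definition}

A hill is a descent. Its region is connected, because flipping a component that avoids $c$ would increase $g$ by (H1) and decrease $g$ by (H2). A downward hill always decreases $f$, whereas an upward hill may leave $f$ unchanged.

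\begin{lemma}[Extraction]\label{lem:extract}
From a descent from $S$ one can compute, in polynomial time, a hill at $S$ in the same direction and of no greater height that flips only vertices flipped by the descent.
\end{lemma}

\begin{lemma}[Transfer]\label{lem:transfer}
Suppose $S$ has an upward hill with region $R$ and allowance $a$, and let $S'\supseteq S$. Unless $R\subseteq S'$, there is a descent from $S'$ of height at most $f(S')+a$. Dually, this holds for a downward hill and $S'\subseteq S$, unless $R\cap S'=\emptyset$.
\end{lemma}

\begin{definition}[Rule]
The \emph{rule} of a hill at $S$ consists of its direction, its ordered region $R$, and the set $\delta(R)\cap\delta(S)$. The rule \emph{applies} to $S'$ if $S'\cap N[R]=S\cap N[R]$.
\end{definition}

If a rule applies to $S'$, then it describes a hill at $S'$ with the same allowance. Indeed, the change in $f$ caused by flipping $Y\subseteq R$ is $f(Y)-2|\delta(Y)\cap\delta(R)\cap\delta(S)|$.

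\begin{example}[A distant cut edge can enable a hill]
Let $u$ and $v$ be joined by three parallel edges. Let $u$ have one more neighbor $w$, and let $v$ have two more neighbors $x,y$. Suppose $w$ is in and $u,v,y$ are out. Adding $u$ raises $f$ by $2$. If $x$ is out, then adding $v$ next leaves $f$ one above its starting value. If $x$ is in, it leaves $f$ one below, and $(u,v)$ is a hill. So a search that starts at the cut edge $wu$ has to discover the cut edge $xv$. In a large graph, such an edge can be arbitrarily far away.
\end{example}

\subsection{Guessing Procedures}

We describe our searches as procedures that make guesses. Each guess has $k^{O(k)}$ options, which receive weights summing to at most one. The weights are uniform unless stated otherwise. The weight of a branch is the product of the weights of its guesses. At each depth, at most $1/p$ branches have weight at least $p$. So for $p=k^{-O(k)}$ we can explore all such branches deterministically, with overhead $k^{O(k)}$.

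We analyze only the branch on which every guess is correct. Any branch is abandoned when its guesses become inconsistent or when it exceeds a bound proved for the correct branch.

\section{Every Graph has a Small Library}\label{sec:library}

In this section we prove the following theorem, assuming Lemma~\ref{lem:reveal}, whose proof is in Section~\ref{sec:reveal}.

\begin{theorem}\label{thm:library}
In time $2^{O(k\log k)}n^{O(1)}$ one can compute a set $\mathcal L$ of rules with the following property. If a set $\alpha\subseteq V$ has a hill of allowance $a$ and height less than $k+1$, then some rule of $\mathcal L$ with allowance at most $a$ applies to $\alpha$.
\end{theorem}

We first show how it implies the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $S=\emptyset$. While some upward rule of $\mathcal L$ applies to $S$ with height less than $k+1$, perform it. If we reach $V$, we have an ordering of width at most $k$.

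By (H2) and Lemma~\ref{lem:pull}, the set $S$ always minimizes $g$ on $[\emptyset,S]$. In particular, it has no downward hill. Suppose that the cutwidth is at most $k$ and $S\ne V$. Take the union of an optimal chain with $S$. This gives a chain from $S$ to $V\prec S$ of height less than $k+1$. By Lemma~\ref{lem:extract} and Theorem~\ref{thm:library}, the loop does not stop at $S$.
\end{proof}

An allowance less than $k+1$ has the form $j+\eta(v)$ with $0\le j\le k$. List these $n(k+1)$ values as $a_1<a_2<\cdots$. We build $\mathcal L$ in $n(k+1)$ rounds, starting from the empty set. In each round we run the procedure $\textsc{Search}(t)$ below for every vertex $t$, using the library from the previous round, and we add every rule it records. We keep only rules with allowance less than $k+1$ and $f(R)\le2k$. A hill at $S$ of height less than $k+1$ meets both conditions, since $f(R)\le f(S)+f(S\sd R)$.

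We prove by induction that after round $i$ the property in Theorem~\ref{thm:library} holds for all $a\le a_i$. Fix a set $\alpha$ whose least hill allowance is $a=a_i$, and assume that $h:=f(\alpha)+a<k+1$. Call a move, chain or hill \emph{low} if its height is less than $h$. By Lemma~\ref{lem:extract}, $\alpha$ has no low descent.

We assume that the hill of allowance $a$ is upward. The downward case is the mirror image: \textsc{Search} treats both directions alike, and Section~\ref{sec:escape} does not use the sign of the tie-breaking term in $g$.

\subsection{The Two Slopes of a Peak}\label{sec:escape}

An \emph{escape} is an upward descent from $\alpha$ of height at most $h$. Every escape has height exactly $h$. This height is attained only by the move of the vertex $t$ whose priority is the fractional part of $h$. Choose an escape for which the set $P$ just before that move has the least value of $g$. Let $\beta\prec\alpha$ be its last set.

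\begin{definition}[Valid pair]
A pair $(A,B)$ is \emph{valid} if $A$ is reached from $P$ by a sequence of low downward hills, and $B$ is reached from $P+t$ by a sequence of low upward hills. Its \emph{swept set} is $W=B\setminus A$. Its \emph{higher side} $S$ is whichever of $A,B$ has the larger value of $g$. A hill at $S$ is \emph{outward} if it is downward and $S=A$, or upward and $S=B$.
\end{definition}

The next lemma is where the choice of $P$ is used. Its proof is in Appendix~\ref{app:slopes}.

\begin{lemma}[Descents stay near the peak]\label{lem:slopes}
Let $(A,B)$ be a valid pair with higher side $S$. Then $f(\alpha)\le f(S)\le k$, and:
\begin{enumerate}[label=(\alph*),nosep]
\item if $S\neq\alpha$, then $S$ has a low hill;
\item every low hill at $S$ is outward, and its region contains a neighbor of $W$.
\end{enumerate}
\end{lemma}

A low hill at $S$ has allowance less than $h-f(S)\le a$. So the lemma and the induction hypothesis give two facts.
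\begin{enumerate}[label=(F\arabic*),nosep]
\item If $S\ne\alpha$, then some rule in the current library describes a low outward hill at $S$ whose region is adjacent to $W$.
\item No low descent from $S$ flips only vertices outside $N[W]$.
\end{enumerate}

\subsection{Soft Regions}

\begin{definition}[Soft region]
Let $0<s<k+1$. An \emph{$s$-soft region} consists of a set $U$ with $f(U)\le4k$, an ordered subset $U^\circ$ that omits at most one vertex of $U$, and a set of \emph{marked} edges in $\delta(U)$. Writing
\[ \varphi(Y)=f(Y)-2\,|\{\text{marked edges with an end in }Y\}|, \]
we require that
\begin{enumerate}[label=(S\arabic*),nosep]
\item $\varphi(Y)\ge0$ for all $Y\subseteq U^\circ$, and
\item $\max\{\varphi(Z),\varphi(Z+v)\}+\eta(v)<s$ for every prefix $Z+v$ of $U^\circ$ ending in $v$.
\end{enumerate}
\end{definition}

A library rule of allowance less than $s$ is an $s$-soft region, with $U^\circ=R-c$ and with its cut boundary edges marked. The set to which the rule originally applied plays no role in the next lemma.

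\begin{lemma}[Revealing]\label{lem:reveal}
Let $f(S)\le k$, and suppose the colors of a vertex set $E$ with respect to $S$ are known. Suppose that no descent from $S$ of height less than $f(S)+s$ flips only vertices outside $E$. Let $U$ be an $s$-soft region each of whose components meets $E$. Let $q$ be the number of edges of $\delta(S)$ that have an end in $U$ and an end outside $E$.

There is a guessing procedure $\textsc{Reveal}(U)$, taking polynomial time per branch, that finds the colors of $N[U]$. The correct branch has weight at least $1-k^{-2}$ if $q=0$, and at least $k^{-O(q)}$ otherwise.
\end{lemma}

\subsection{Constructing a Rule}

The search maintains a set $E$ of \emph{explored} vertices, their colors with respect to $P$, and a chain from $A$ to $B$. We always have $N[W]\subseteq E$. Outside $W$, the sets $A$, $P$ and $B$ agree. Consequently the higher side $S$ and the \emph{slack} $s=h-f(S)$ can be computed from explored data, although the rest of $P$ is unknown. Each call $\textsc{Reveal}(U)$ adds $N[U]$ to $E$.

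A vertex is \emph{free} if it has the color that an outward hill flips, that is, out when $S=B$ and in when $S=A$. Let $S^*$ be the set that agrees with $S$ on $E$ and makes every unexplored vertex free. Let $\kappa(Y)$ count the edges of $\delta(S)$ that have both ends in $E$ and their free end in $Y$. Put
\[ \psi(Y)=f(Y)-2\kappa(Y). \]
This function is submodular and at least $-2k$. For $X\subseteq R$, let $\rho_X(R)$ be the minimum of $\psi$ on $[X,R]$, and let $Y_X(R)$ be the unique maximal set attaining it.

\begin{framed}
\noindent$\textsc{Search}(t)$. Set $E=N[t]$ and guess the colors of $N(t)$. Set $A=P$ and $B=P+t$. Repeat the following steps.
\begin{enumerate}[leftmargin=*]
\item \emph{Record.} The chain between $A$ and $B$ is a descent from $S$. Apply Lemma~\ref{lem:extract} and record the resulting rule.
\item \emph{Tentative run.} Start at $S^*$ with $U=\emptyset$. While some outward library rule of allowance less than $s$ applies and is adjacent to $W\cup U$, perform it and add its region to $U$. Stop as soon as a rule decreases $f$ or makes $f(U)>2k$.
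\item \emph{Check.} If $U\ne\emptyset$, call $\textsc{Reveal}(U)$. If the colors of $N[U]$ agree with $S^*$, \emph{commit} the run by applying it to $S$. Otherwise discard it.
\item \emph{Probe.} If the run was empty, guess a free neighbor $x$ of $W$, set $X=\{x\}$, and repeat the following \emph{pass}.
\begin{enumerate}[nosep]
\item Guess an integer $\rho\in[-2k,2k]$. Take all library regions $R'\supseteq X$ of allowance less than $s$ with $\rho_X(R')=\rho$. Let $Q$ be the union of their sets $Y_X(R')$.
\item Choose an inclusion-minimal subfamily whose sets $Y_X(R')$ cover $Q$. Call $\textsc{Reveal}(R')$ for each of its members.
\item Guess whether to stop probing. If not, guess a vertex of $N(Q)$ and add it to $X$.
\end{enumerate}
\end{enumerate}
\end{framed}

A recorded rule depends only on the colors of $N[W]$. It is therefore a genuine rule on every branch, whether or not the guesses describe $P$.

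\begin{lemma}[Few probes suffice]\label{lem:cover}
In each pass, $f(Q)\le4k$, and the minimal subfamily has at most $20k$ members.
\end{lemma}
\begin{proof}
Let $Y=Y_X(R')$ be one of the sets, and let $T\supseteq X$. Since $T\cap Y\in[X,R']$,
\[ \psi(T\cup Y)\le\psi(T)+\rho-\psi(T\cap Y)\le\psi(T). \]
So every nonempty union of these sets has $\psi\le\rho\le2k$, and hence $f\le4k$.

Let $Y_1,\dots,Y_m$ be the minimal cover, with $m\ge2$. Let $D_i\neq\emptyset$ be the set of vertices that lie only in $Y_i$. Since $G$ is connected, there is an edge $e_i$ from $D_i$ to a vertex $z_i\notin D_i$. At most $4k$ indices have $z_i\notin Q$. For every other index, $z_i$ lies in some $Y_j$ with $j\ne i$.

Choose each set independently with probability $1/2$. For each of these other indices, with probability at least $1/4$ the union of the chosen sets contains $z_i$ and misses $D_i$. The edges $e_i$ for which this happens are distinct and leave that union. The union has at most $4k$ leaving edges, so there are at most $16k$ such indices.
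\end{proof}

\subsection{Analysis of the Search}

We follow the correct branch of $\textsc{Search}(t)$ until the higher side is $\alpha$. Throughout, $(A,B)$ is valid, because a committed run consists of low outward hills at the true sets.

Call an edge of $\delta(P)$ \emph{hidden} if it has an unexplored end. Such an edge has no end in $W$, so the hidden edges are exactly the edges of $\delta(S)$ with an unexplored end. There are at most $k$ of them initially, and an edge never becomes hidden again.

\begin{claim}\label{cl:legal}
Every call to \textsc{Reveal} meets the hypotheses of Lemma~\ref{lem:reveal}.
\end{claim}
\begin{proof}
The hypothesis on $S$ follows from (F2). A probe is $s$-soft and connected, and it contains the explored vertex $x$.

Now consider a run $U$. Each component of $U$ contains a neighbor of $W$, which is explored. Also $f(U)\le4k$, since the last rule adds at most $2k$ boundary edges. Mark the edges of $\delta(U)\cap\delta(S^*)$, so that $\varphi(Y)=f(S^*\sd Y)-f(S^*)$. Let $U^\circ$ be $U$ without its last vertex, in the order of the run.

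Every hill of the run except possibly the last leaves $f$ unchanged, and this gives (S2). If $R_1$ is the region of the first such hill, then $\varphi(R_1)=0$ and $\varphi\ge0$ on subsets of $R_1$. Submodularity then gives $\varphi(Y)\ge\varphi(Y\cup R_1)$. Repeating this for the later hills, and applying (H1) to the last one, gives (S1).
\end{proof}

\begin{claim}\label{cl:discard}
A discarded run uncovers a hidden edge.
\end{claim}
\begin{proof}
Some unexplored vertex of $N[U]$ is not free. Walk to it through $U$, starting from an explored vertex of $U$. All explored vertices of $U$ are free. So the first non-free vertex on the walk is unexplored, and the edge entering it is a hidden edge with both ends in $N[U]$.
\end{proof}

\begin{claim}\label{cl:probe}
Suppose $S\neq\alpha$ and the run is empty. Then Step 4 has a branch that uncovers $p\ge1$ hidden edges and makes at most $2p+1$ passes.
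\end{claim}
\begin{proof}
Let $R$ be the region of a rule given by (F1). This rule applies to $S$ but not to $S^*$. So some neighbor of $R$ is unexplored and not free, and a hidden edge joins it to $R$.

The correct guesses are as follows. Choose $x\in R$ adjacent to $W$. In each pass choose $\rho=\rho_X(R)$, so that $Y_X(R)\subseteq Q$. Stop if $R\subseteq Q$. Otherwise add to $X$ a vertex of $R\cap N(Q)$, which exists because $R$ is connected. The added vertex lies outside $Y_X(R)$, so adding it increases $\rho_X(R)$ by at least one. When we stop, $N[R]$ is explored, and so $p\ge1$.

For $Y\subseteq R$ we always have $\psi(Y)\ge f(S\sd Y)-f(S)$. By (H2), the right side is at least $\mu:=f(S\sd R)-f(S)$. So $\rho_X(R)\ge\mu$ at the start. At the end, $\rho_X(R)\le\psi(R)=\mu$. Each uncovered edge lowers $\rho_X(R)$ by at most two. Hence at most $2p$ vertices are added to $X$.
\end{proof}

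\begin{proof}[Proof of Theorem~\ref{thm:library}]
We count the iterations on the correct branch. By Claims~\ref{cl:discard} and~\ref{cl:probe}, at most $k$ iterations discard a run or probe. At most $2k$ iterations commit a run that decreases $f$.

Every other iteration commits a run that leaves $f$ unchanged. Such a run is upward. It did not stop because of $f(U)>2k$, since a committed run joins two sets with $f\le k$. So it stopped because no rule was available. The next iteration then either works on $A$ or has an empty run. Thus no two iterations of this last kind are consecutive.

It follows that the higher side becomes $\alpha$ within $O(k)$ iterations. Step 1 then records a rule that applies to $\alpha$. Its height at $\alpha$ is at most $h$, so its allowance is at most $a$.

Next we bound the weight of this branch. The initial guess has weight at least $2^{-2k}$. There are $O(k)$ passes in total, by Claim~\ref{cl:probe}. The guess of $x$ has at most $k$ options, and the other guesses in Step 4 have $O(k)$ options by Lemma~\ref{lem:cover}. The same lemma bounds the number of calls to \textsc{Reveal} by $O(k^2)$. The calls with $q=0$ together contribute $(1-k^{-2})^{O(k^2)}=\Omega(1)$. The values of $q$ in the other calls sum to at most $k$. So the branch has weight $k^{-O(k)}$ and is explored. This completes the induction.

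Finally, each search records $k^{O(k)}$ rules, regardless of the size of the library. Hence $|\mathcal L|\le k^{O(k)}n^2$. Each branch takes time polynomial in $n$ and $|\mathcal L|$, which gives the stated running time.
\end{proof}

\section{Anatomy of a Cut in a Soft Region}\label{sec:reveal}

In this section we prove Lemma~\ref{lem:reveal}. Colors refer to $S$. The $q$ edges counted in the lemma are the \emph{target edges}. A descent from $S$ is \emph{forbidden} if it has height less than $f(S)+s$ and flips only vertices outside $E$. By hypothesis there is no forbidden descent.

We give weight $1-k^{-2}$ to the guess that $q=0$. In that case the colors propagate from $E$ along the edges incident with $U$. From now on assume $q\ge1$. We write $K$ for a sufficiently large fixed power of $k$.

\subsection{Cells}

A vertex is \emph{pinned} once its color is known or guessed. Initially the vertices of $E$ are pinned.

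We first pin the at most $4k+1$ unexplored vertices of $N(U)\cup(U\setminus U^\circ)$. Connect them to $E$ by a minimal forest of edges incident with $U$, in which each tree has exactly one explored vertex. Cutting the forest at these vertices and at its branch vertices gives $O(k)$ paths. The required colors are determined by the set of paths whose two ends differ in color. Each such path contains a target edge. So we guess the size of this set and then the set itself, with weight at least $K^{-q}$.

A \emph{cell} is a component of the subgraph induced by the unpinned vertices of $U$. Every cell lies in $U^\circ\setminus E$, and all its neighbors are pinned.

\begin{lemma}\label{lem:mono}
If all neighbors of a cell have the same color, then the whole cell has that color.
\end{lemma}
\begin{proof}
Otherwise, let $Y\neq\emptyset$ be the set of vertices of the other color in the cell. Then $\emptyset\ne\delta(Y)\subseteq\delta(S)$. Flip $Y$ in the reverse of the order of $U^\circ$. At each time, the unflipped part is $Y\cap Z$ for a prefix $Z$ of $U^\circ$, and the cut has size $f(S)-f(Y)+f(Y\cap Z)$. By submodularity and (S1),
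\[ f(Y\cap Z)-f(Y)\le f(Z)-f(Y\cup Z)\le\varphi(Z)-\varphi(Y\cup Z)\le\varphi(Z). \]
By (S2), this is a forbidden descent.
\end{proof}

It remains to refine the cells that have neighbors of both colors.

\subsection{Segmentation}

Fix such a cell $D$, and consider only the edges with an end in $D$. Take a maximum family of edge-disjoint paths through $D$ from pinned in-vertices to pinned out-vertices. Call these paths \emph{rails}, and let $\theta$ be their number. Each rail contains a target edge, so $1\le\theta\le q\le k$.

A set $M\subseteq D$ is \emph{tight} if coloring $M$ in and $D\setminus M$ out cuts exactly $\theta$ of these edges. Its cut then consists of one edge from each rail. The tight sets are closed under union and intersection. Compute a maximal nested sequence $M_0\subset M_1\subset\dots\subset M_\ell$ of tight sets.

For $i<j$, call $M_j\setminus M_i$ \emph{good} if it is connected and the cuts of $M_i$ and $M_j$ share no edge. Starting from $M_0$, repeatedly advance to the first later set for which the difference is good. This produces \emph{segments} $C_1,\dots,C_m$, followed by a remainder that is empty or not good.

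The edges leaving a segment form a \emph{left bundle} and a \emph{right bundle}, each with $\theta$ edges. For $i<m$, the right bundle of $C_i$ is the left bundle of $C_{i+1}$, and its edges join these two segments. Let $C$ be a segment or a union of consecutive segments. For $Y\subseteq C$, let $\tau_C(Y)$ be the number of cut edges incident with $C$ when $Y$ and the outer ends of the left bundle are in, and all other vertices are out. The function $\tau_C$ is submodular and at least $\theta$.

\begin{definition}[Easy segment]
A segment $C$ is \emph{easy} if the order induced on $C$ by $U^\circ$, or the reverse of that order, satisfies
\[ \max\{\tau_C(Y),\tau_C(Y+v)\}-\theta+\eta(v)<s \]
for every prefix $Y+v$ ending in $v$. Otherwise $C$ is \emph{hard}.
\end{definition}

Easiness can be tested directly. Reversing an order and complementing the colors preserves all cut sizes. So an easy segment can be crossed within the same bound from right to left as well.

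\begin{lemma}\label{lem:hard}
There are $O(k)$ hard segments.
\end{lemma}
\begin{proof}
Each prefix $Z$ of $U^\circ$ satisfies $f(Z)\le\varphi(Z)+8k<9k+1$. Segments are connected, so $Z$ splits at most $9k$ of them. Associate with each segment the interval of positions in $U^\circ$ from its first vertex to its last. No position lies in more than $9k+2$ of these intervals.

Suppose there are more than $4(9k+2)$ hard segments. Interval graphs are perfect, so five hard segments have pairwise disjoint intervals. By the Erd\H{o}s--Szekeres theorem, three of them, $C_p,C_i,C_r$ with $p<i<r$, occur in $U^\circ$ in this order or in the opposite order. By symmetry, assume the former.

Let $Z$ be a prefix that contains $C_p$ and misses $C_r$, and put $Y=Z\cap C_i$. Form $Z'$ from $Z$ by adding all segments between $C_p$ and $C_i$ and removing all segments between $C_i$ and $C_r$. No marked edge is affected. If an edge of a bundle of $C_i$ is cut by $Z'$, then $Z$ also cuts an edge of its rail on that side of $C_i$, between $C_p$ and $C_r$. Hence $\varphi(Z')\le\varphi(Z)$. Using (S1),
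\[ \tau_{C_i}(Y)-\theta=\varphi(Z')-\varphi(Z'\setminus C_i)\le\varphi(Z). \]
This applies to the prefixes just before and just after each vertex of $C_i$. By (S2), $C_i$ is easy, a contradiction.
\end{proof}

Call $C_i$ \emph{quiet} if $C_{i-k-2},\dots,C_{i+k+2}$ all exist and are easy. By Lemma~\ref{lem:hard}, only $O(k^2)$ segments are not quiet.

\begin{lemma}\label{lem:quiet}
No edge of $\delta(S)$ is incident with a quiet segment.
\end{lemma}
\begin{proof}
Let $C_i$ be quiet. At most $k$ segments contain both colors. So there are single-colored segments $C_p$ and $C_r$ with $i-k-2\le p\le i-2$ and $i+2\le r\le i+k+2$. Let $I$ be the union of the segments strictly between them. It suffices to show that $I$ has a single color.

Suppose $C_p\subseteq S$. Add the vertices of $I\setminus S$ to $S$ from left to right, using the orders that witness easiness. For each prefix $Y$ of this order of $I$,
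\[ f(S\cup Y)-f(S)\le\tau_I\big((S\cap I)\cup Y\big)-\tau_I(S\cap I)\le\tau_I(Y)-\tau_I(S\cap Y)\le\tau_I(Y)-\theta. \]
The first inequality is an equality if $C_r$ is out. If $C_r$ is in, adding vertices is only cheaper. So the chain has height less than $f(S)+s$, and $f(S\cup I)\le f(S)$. It is a forbidden descent unless $I\subseteq S$. The case $C_r\subseteq S$ is symmetric.

If both $C_p$ and $C_r$ are out, apply the same height bound to the complement of $S$. It gives a downward chain from $S$ to $S\setminus I$ of height less than $f(S)+s$. Here $f(S\setminus I)=f(S)-f(S\cap I)$. So this chain is a forbidden descent unless $S\cap I=\emptyset$.
\end{proof}

\subsection{Refining a Cell}

We choose $O(k^2)$ tight sets as \emph{checkpoints}. They are $M_0$, $M_\ell$, and three sets for every non-quiet segment $M_j\setminus M_i$, namely $M_i$, $M_{j-1}$ and $M_j$. The checkpoints divide $D$ into \emph{gaps}. Each nonempty gap is of one of four types:
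\begin{enumerate}[label=(\roman*),nosep]
\item $M_0$ or $D\setminus M_\ell$;
\item a single difference $M_j\setminus M_{j-1}$;
\item a difference that is not good;
\item a union of quiet segments.
\end{enumerate}

Along each rail, list its two endpoints and the ends of its edges in checkpoint cuts. The first listed vertex is in and the last is out. We guess which of two cases holds.

\paragraph{Case 1: on some rail, a listed out-vertex precedes a listed in-vertex.}
Guess these two vertices and pin them. This has weight at least $1/K$. The rail now contains two edge-disjoint paths from a pinned in-vertex to a pinned out-vertex.

\paragraph{Case 2: on every rail, the listed colors switch exactly once.}
A rail switches either on an edge of a checkpoint cut or inside a gap. Its \emph{place} is the first checkpoint whose cut contains that edge, or that gap. There are $O(k^2)$ possible places.

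Suppose that $r$ places are used, by $\theta_1,\dots,\theta_r$ rails respectively. Guess $r$, the places, the numbers $\theta_i$, and then the assignment of rails to places. This determines the colors of all listed vertices, and we pin them. The weight is at least
\begin{equation}\label{eq:weight}
K^{-r}\,\frac{\theta_1!\cdots\theta_r!}{\theta!}.
\end{equation}
Case 1 also meets this bound if we set $r=1$ and $\theta_1=\theta$.

\medskip
We repeat this refinement until no cell has neighbors of both colors. Lemma~\ref{lem:mono} then gives all remaining colors.

\begin{proof}[Proof of Lemma~\ref{lem:reveal}]
It remains to bound the total weight of the refinements. A \emph{unit} is either a cell with neighbors of both colors or a target edge with both ends pinned. The \emph{flow} of a cell is its number of rails, and the flow of an edge is one. Let $\Lambda$ be the total flow of the units, $\nu$ their number, and $\xi$ the number of units that are edges. Each of these quantities is at most $q$.

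None of the three decreases in a refinement. Indeed, each old rail still contains a path from a pinned in-vertex to a pinned out-vertex within one new unit. In Case 2 we take this path at the place of the rail. We assign the rail to that unit.

We claim that each refinement increases $\Lambda+\nu+\xi$ by at least $\max\{1,r-1\}$. In Case 1, $\Lambda$ increases. In Case 2, rails with different places are assigned to different units, so $\nu$ increases by at least $r-1$. Suppose then that $r=1$. If the common place is a checkpoint, then $\xi$ increases. Otherwise it is a gap, and we go through the four types.

For types (i) and (ii), no tight set agrees with the new pins. For type (i), this is because $M_0$ and $M_\ell$ are the smallest and largest tight sets. For type (ii), such a tight set $M$ would make $(M\cap M_j)\cup M_{j-1}$ a tight set strictly between $M_{j-1}$ and $M_j$. So $\Lambda$ increases, by the max-flow min-cut theorem.

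For type (iii), every rail enters the gap, so the two bounding cuts share no edge. The gap is therefore disconnected. Each of its components has an edge in one of the bounding cuts and so carries a rail. Hence $\nu$ increases. Type (iv) is impossible by Lemma~\ref{lem:quiet}. This proves the claim.

It follows that the values of $r$ sum to at most $6q$ over all refinements. To control the factorials in \eqref{eq:weight}, let $\Psi$ be the product of $\lambda!$ over all units, where $\lambda$ is the flow of the unit. A new unit with flow $\lambda\le k$ and with $\theta'$ assigned rails satisfies $\lambda!\le\theta'!\,k^{\lambda-\theta'}$. Therefore
\[ \frac{\Psi_{\rm new}}{\Psi_{\rm old}}\le\frac{\theta_1!\cdots\theta_r!}{\theta!}\;k^{\Lambda_{\rm new}-\Lambda_{\rm old}}. \]
So the weight \eqref{eq:weight} is at least $K^{-r}k^{-(\Lambda_{\rm new}-\Lambda_{\rm old})}\Psi_{\rm new}/\Psi_{\rm old}$, and the product of these bounds telescopes. Initially $\Psi\le q!$, and finally $\Psi\ge1$. The refinements thus have total weight at least $K^{-6q}k^{-q}/q!$. Including the guess $q\neq0$ and the initial pins, the correct branch has weight $k^{-O(q)}$.
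\end{proof}

\begin{thebibliography}{99}
\bibitem{Anand} A. Anand. Greedy region growing: improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237, 2026.
\bibitem{BJT} H. L. Bodlaender, L. Jaffke, and J. A. Telle. Typical sequences revisited --- computing width parameters of graphs. arXiv:1905.03643, 2019.
\bibitem{BK96} H. L. Bodlaender and T. Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. \emph{J. Algorithms} 21, 1996.
\bibitem{BW09} G. R. Brightwell and P. Winkler. Submodular percolation. \emph{SIAM J. Discrete Math.} 23, 2009.
\bibitem{GPRTW19} A. C. Giannopoulou, M. Pilipczuk, J.-F. Raymond, D. M. Thilikos, and M. Wrochna. Cutwidth: obstructions and algorithmic aspects. \emph{Algorithmica} 81, 2019.
\bibitem{GS84} E. M. Gurari and I. H. Sudborough. Improved dynamic programming algorithms for bandwidth minimization and the MinCut linear arrangement problem. \emph{J. Algorithms} 5, 1984.
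\bibitem{JJPS} K. Jacobsen, K. Jansen, L. Pirotton, and B. Schumacher. New insights into the parameterized complexity of cutwidth. arXiv:2611.34501, 2026.
\bibitem{JPSVW} C. Jin, M. Purohit, Z. Svitkina, E. Vee, and J. R. Wang. New tools for peak memory scheduling. arXiv:2312.13526, 2023.
\bibitem{KB70} D. E. Knuth and P. B. Bendix. Simple word problems in universal algebras. In \emph{Computational Problems in Abstract Algebra}, 1970.
\bibitem{KO26} T. Korhonen and S. Oum. Branch-width of connectivity functions is fixed-parameter tractable. arXiv:2601.04756, 2026.
\bibitem{Liu87} J. W. H. Liu. An application of generalized tree pebbling to sparse matrix factorization. \emph{SIAM J. Algebraic Discrete Methods} 8, 1987.
\bibitem{Marx06} D. Marx. Parameterized graph separation problems. \emph{Theoret. Comput. Sci.} 351, 2006.
\bibitem{MS88} B. Monien and I. H. Sudborough. Min cut is NP-complete for edge weighted trees. \emph{Theoret. Comput. Sci.} 58, 1988.
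\bibitem{Nag12} H. Nagamochi. Linear layouts in submodular systems. In \emph{ISAAC}, 2012.
\bibitem{Tam11} H. Tamaki. A polynomial time algorithm for bounded directed pathwidth. In \emph{WG}, 2011.
\bibitem{TSB05} D. M. Thilikos, M. Serna, and H. L. Bodlaender. Cutwidth I: a linear time fixed parameter algorithm. \emph{J. Algorithms} 56, 2005.
\bibitem{Yan85} M. Yannakakis. A polynomial algorithm for the min-cut linear arrangement of trees. \emph{J. ACM} 32, 1985.
\end{thebibliography}

\appendix

\section{Hills (Deferred Proofs from Section~\ref{sec:prelim})}\label{app:prelim}

In each proof we treat one direction. The other follows by exchanging unions and intersections.

\begin{proof}[Proof of Lemma~\ref{lem:pull}]
The set $Z\cap T$ lies in $[S,T]$. By submodularity,
\[ g(Z\cup T)\le g(Z)+g(T)-g(Z\cap T)\le g(Z). \]
Since the minimizer is unique, the last inequality is strict unless $Z\cap T=T$. The set $T$ also minimizes $f$ on $[S,T]$, so the weak inequality holds for $f$ too. A surviving move flips the same vertex as before, between sets whose cuts are no larger. So its height does not increase.
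\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Let the descent be $S=Z_0\subset Z_1\subset\cdots$. Let $i$ be the first index for which $[S,Z_i]$ contains a set $\prec S$, and let $T$ minimize $g$ on $[S,Z_i]$. By the choice of $i$, the set $T$ contains the vertex $c$ of $Z_i\setminus Z_{i-1}$, and $S$ minimizes $g$ on $[S,T-c]$.

Intersect $Z_0,\dots,Z_i$ with $T$. By Lemma~\ref{lem:pull}, this gives a chain from $S$ to $T$ of no greater height. It ends with $c$ and satisfies (H1) and (H2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Take the union of the hill with $S'$. Consider a surviving move, which adds a vertex $v\notin S'$, and let $Z$ be either end of the original move. Then $S'\cap Z\in[S,S\cup R-c]$. Indeed, $Z$ contains $c$ only if $v=c$, and in that case $c\notin S'$. By (H1),
\[ f(S'\cup Z)\le f(S')+f(Z)-f(S'\cap Z)\le f(S')+f(Z)-f(S). \]
So the new chain has height at most $f(S')+a$. By (H2) and Lemma~\ref{lem:pull}, its last set $S'\cup R$ satisfies $S'\cup R\prec S'$ unless $R\subseteq S'$.
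\end{proof}

\section{The Two Slopes (Deferred Proofs from Section~\ref{sec:library})}\label{app:slopes}

\begin{proof}[Proof of Lemma~\ref{lem:slopes}]
By (H2) and Lemma~\ref{lem:pull}, applied one hill at a time, $A$ minimizes $g$ on $[A,P]$ and $B$ minimizes $g$ on $[P+t,B]$. In particular, $f(A)\le k$ and $f(B)\le k$.

We next show, by induction on the hills leading to $A$, that $\alpha\subseteq A$, that there is a low chain from $\alpha$ to $A$, and that $\alpha\preceq A$. Given $\alpha\subseteq A$, the chain is obtained by intersecting the chain from $\alpha$ to $P$ with $A$. Then $\alpha\preceq A$, because $\alpha$ has no low descent. So $f(\alpha)\le f(A)$. By Lemma~\ref{lem:transfer}, a further low downward hill at $A$ must avoid $\alpha$, since otherwise $\alpha$ would have a low descent. This completes the induction, and it also gives $f(\alpha)\le f(S)$.

Similarly, taking the union with $B$ of the chain from $P+t$ to $\beta$ gives a low chain from $B$ to $B\cup\beta\preceq\beta\prec\alpha$. We therefore have an escape
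\begin{equation}\label{eq:escape}
\alpha\to A\to P\to P+t\to B\to B\cup\beta,
\end{equation}
in which only the move of $t$ is not low.

\paragraph{Part (a).}
If $S=A\ne\alpha$, then the chain from $A$ back to $\alpha$ is a low descent. If $S=B$, then $B\succ A\succeq\alpha\succ B\cup\beta$, so the last part of \eqref{eq:escape} is a low descent. In both cases, apply Lemma~\ref{lem:extract}.

\paragraph{Part (b).}
Let $R$ be the region of a low hill at $S$ that violates (b), and put $T=S\sd R$. In each of four cases we construct an upward descent from $\alpha$ that is either low, or is an escape that moves $t$ from a set $\prec P$. Both outcomes are contradictions.

\emph{Case 1: $S=A$ and the hill is upward.} Since $A$ minimizes $g$ on $[A,P]$, we have $T\not\subseteq P$. Follow \eqref{eq:escape} up to $A$, take the hill, and continue with the union of the rest of \eqref{eq:escape} with $T$. If $t\in R$, this chain is low. Otherwise it moves $t$ from $P\cup T\prec P$.

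\emph{Case 2: $S=B$ and the hill is downward.} Since $f(\alpha)\le f(B)$, Lemma~\ref{lem:transfer} shows that $R$ avoids $\alpha$. Since $B$ minimizes $g$ on $[P+t,B]$, the region $R$ meets $P+t$. Intersect the part of \eqref{eq:escape} from $\alpha$ to $B$ with $T$. Then take the hill backward from $T$ to $B$, and continue to $B\cup\beta$. If $t\in R$, this chain is low. Otherwise it moves $t$ from $P\cap T\prec P$.

In the remaining two cases the hill is outward, and $R$ is disjoint from $N[W]$. So flipping a subset of $R$ changes $f$ and $g$ by the same amounts at every set in $[A,B]$. In particular, flipping all of $R$ decreases $g$ and does not increase $f$.

\emph{Case 3: $S=A$.} The pair $(A\setminus R,B)$ is valid, so there is a low chain from $\alpha$ to $A\setminus R$. Continue along the chain from $A$ to $B$ with $R$ removed. Then add $R$ back by reversing the hill. These last moves are low because $f(B)\le f(A)$. Finish with the chain from $B$ to $B\cup\beta$. The move of $t$ now starts from $P\setminus R\prec P$.

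\emph{Case 4: $S=B$.} Go from $\alpha$ to $A$, and add $R$ in the order of the hill. These moves are low because $f(A)\le f(B)$. Continue along the chain from $A$ to $B$ with $R$ added. The pair $(A,B\cup R)$ is valid, so there is a low chain from $B\cup R$ to a set $\prec\alpha$. The move of $t$ now starts from $P\cup R\prec P$.
\end{proof}

\end{document}
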